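# Riesz Transforms on $L^p$ Spaces, $p>2$, without Geometric Assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=D^*D$, where $D$ is a gradient obeying the chain rule. Examples are real symmetric elliptic operators on arbitrary open sets and Laplacians on arbitrary Riemannian manifolds. We prove that the estimate $\|De^{-tL}\|_{p\to p}\le Kt^{-1/2}$, for one $p>2$, implies that $DL^{-1/2}$ is bounded on $L^q$ for all $1<q<p$. No doubling, Poincaré inequality, kernel bound or boundary regularity is assumed. For the Dirichlet problem on any open subset of $\mathbb R^n$, the estimate is equivalent to a local inequality for solutions, and also to the boundedness of the Riesz transform from $L^{p,1}$ to $L^p$. In the general setting even restricted weak type $(p,p)$ can fail.

## 1. Introduction

Let $\Omega$ be an open subset of $\mathbb R^n$, $n\ge2$, and let
$$\mathcal L=-\operatorname{div}(A(x)\nabla)\quad\text{on }\Omega \tag{1.1}$$
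carry the Dirichlet boundary condition. The matrix $A$ is real, symmetric, bounded, measurable and uniformly elliptic on $\mathbb R^n$. Functions on $\Omega$ are extended by zero, and we write $\|h\|_{r,Q}=(|Q|^{-1}\int_Q|h|^r)^{1/r}$.

For $\Omega=\mathbb R^n$ or a bounded Lipschitz domain, Shen [18] showed that $\nabla\mathcal L^{-1/2}$ is bounded on $L^p$, $p>2$, exactly when local solutions satisfy
$$\|\nabla u\|_{p,Q}\le C\|\nabla u\|_{2,2Q}. \tag{1.2}$$
On doubling manifolds with a Poincaré inequality, Auscher, Coulhon, Duong and Hofmann [1] described the range of exponents through the gradient of the heat semigroup. Our aim is to obtain such characterizations with no assumption on the geometry.

Let $X$ be a $\sigma$-finite measure space and $\mathcal H$ a separable Hilbert space. All spaces are real. Let $D$ be a closed operator from $L^2(X)$ to $L^2(X;\mathcal H)$ with dense domain $\mathcal V$. We assume only the chain rule: if $u\in\mathcal V$ and $\phi$ is Lipschitz and piecewise $C^1$ with $\phi(0)=0$, then
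$$\phi(u)\in\mathcal V,\qquad D\phi(u)=\phi'(u)Du,\qquad Du=0\ \text{ a.e. on each set }\{u=c\}. \tag{1.3}$$
Put $L=D^*D$. The Riesz transform $R=DL^{-1/2}$ is the contraction on $L^2$ that vanishes on $\ker L$ and satisfies $RL^{1/2}=D$.

This setting contains (1.1), with $D=A^{1/2}\nabla$, as well as the Neumann and mixed problems on any open set. It also contains the Laplacian of any weighted Riemannian manifold. We consider the condition
$$\|De^{-tL}f\|_p\le Kt^{-1/2}\|f\|_p\qquad\text{for all }t>0,\ f\in L^2\cap L^p. \tag{$G_p$}$$

Our results are the following three theorems.

**Theorem A.** *Assume (1.3), and let $2<p_0\le\infty$. The following are equivalent.*

*i) $(G_p)$ holds for every $2<p<p_0$.*

*ii) $R$ is bounded on $L^p$ for every $1<p<p_0$.*

*More precisely, if $(G_p)$ holds for one $p\in(2,\infty]$, then $\|Rf\|_q\le C\|f\|_q$ for $1<q<p$, where $C$ depends only on $p$, $q$ and $K$.*

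The proof uses neither balls nor kernels. An obstacle problem splits $L^{-1/2}f$ as $v+w$, where $w\ge0$ and $v$ is superharmonic on $\{w>0\}$. Roughly, $v$ contains the scales larger than $w(x)$, and $w$ the smaller ones. The main step, Proposition 3.1, shows that $Dv$ and $Dw$ are rarely large at the same point. Hence $\|Rf\|_q^q$ is almost additive under the splitting, while the natural bound for it decreases by a fixed factor. This permits an absorption.

For the operator (1.1) we also reach the endpoint.

**Theorem B.** *Let $\Omega\subset\mathbb R^n$ be any open set, and let $2<p<\infty$. The following are equivalent.*

*i) For every cube $Q$, of side $\ell$, and every $u\in W^{1,2}_0(\Omega)$ with $\mathcal Lu=0$ in $\Omega\cap2Q$,*
$$\|\nabla u\|_{p,Q}\le C\ell^{-1}\|u\|_{2,2Q}. \tag{1.4}$$

*ii) $\mathcal L$ satisfies $(G_p)$.*

*iii) $\nabla\mathcal L^{-1/2}$ is bounded from the Lorentz space $L^{p,1}(\Omega)$ to $L^p(\Omega)$.*

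*In particular, (1.4) is necessary for boundedness on $L^p(\Omega)$, and sufficient for boundedness on $L^q(\Omega)$ for all $1<q<p$.*

In Theorem A, by contrast, the restriction $q<p$ cannot be relaxed even to a restricted weak type bound.

**Theorem C.** *For each $2<p<\infty$ there is an operator $D$ satisfying (1.3) and $(G_p)$ for which $R$ is not bounded from $L^{p,1}$ to $L^{p,\infty}$.*

**Remark 1.5.** Theorem A is Theorem 1.3 of [1] with both geometric hypotheses removed. Earlier extensions kept doubling and replaced the Poincaré inequality by a reverse Hölder inequality for gradients [2], or required it only outside a compact set [11]. See also [7], and [10] for recent results under curvature conditions. As far as we know, the implication was open even under doubling and a Gaussian upper bound.

Without doubling, the closest result is due to P. Chen, Duong, J. Li and Yan [4]. They obtain all $2<q<\infty$ from the pointwise inequality $|\nabla e^{-tL}f|^2\le Ce^{-tL}|\nabla f|^2$. That inequality implies $(G_\infty)$, so their theorem is contained in Theorem A.

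**Remark 1.6.** The range $1<q<2$ is not new, and needs no hypothesis. R. Chen, Jiang, B. Li and H.-Q. Li [5] proved it using the obstacle decomposition of Ouyang, Spector and Stockdale [16]. Lemma 2.4 below is a variant of that decomposition. What is new is its use for $q>2$.

**Remark 1.7.** Condition (1.2) implies (1.4) by Caccioppoli's inequality, but on general open sets it is too strong. Take $\mathcal L=-\Delta$ on $\{|x|>1\}$, $n\ge3$. The Riesz transform is bounded on $L^p$ exactly for $1<p<n$ (see [8, 13], and [12] for exterior Lipschitz domains). Yet $u=1-|x|^{2-n}$ violates (1.2) on large cubes for every $p>2$.

In this example (1.4) holds with $p=n$. Indeed, let $u$ be harmonic and bounded by $1$ on $\{1<|x|<r\}$, $r\ge4$, and zero on the unit sphere. Then $u$ differs from a bounded harmonic function on $\{|x|<r\}$ by at most $|x|^{2-n}$. Hence $|\nabla u|\le C(r^{-1}+|x|^{1-n})$ for $|x|<r/2$. With the usual local gradient bounds this gives (1.4). So $L^{p,1}$ cannot be replaced by $L^p$ in Theorem B.

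A Lorentz endpoint of this kind was found for manifolds with ends by He [9]. We do not treat the weighted inequalities of [18].

Section 2 contains the decomposition and two lemmas on thin sets. Theorems A, B and C are proved in Sections 3, 4 and 5.

## 2. Some Preliminaries

By (1.3) and polarization, the product rule holds for bounded elements of $\mathbb R+\mathcal V$. Also $\|Du\|_2^2$ is a Dirichlet form. Thus $e^{-tL}$ and
$$J_t=(1+t^2L)^{-1}$$
are positivity preserving contractions on every $L^r$, and $e^{-tL}$ is a bounded analytic semigroup on $L^r$ for $1<r<\infty$ [20].

In Sections 2 and 3 we assume $(G_p)$ and fix $2<q<p<\infty$. The case $p=\infty$ reduces to this one by interpolation with $L^2$. Constants depend only on $p,q,K$. Taking the Laplace transform in $(G_p)$ gives
$$\|tDJ_t\|_{p\to p}\le C. \tag{2.1}$$

To keep all norms finite we truncate $L^{-1/2}$. For $0<\varepsilon<1$ put
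$$I=\frac2\pi\int_\varepsilon^{1/\varepsilon}J_t\,dt,\qquad \mathcal B=LI=\frac2\pi\int_\varepsilon^{1/\varepsilon}(1-J_t)\frac{dt}{t^2}.$$
By (2.1) and interpolation, $DI$ is bounded on $L^r$ for $2\le r\le p$. Its norm may depend on $\varepsilon$, but no constant below will. The spectral theorem gives
$$\|DIf\|_2\le\|f\|_2,\qquad\|\mathcal B\xi\|_2\le\|D\xi\|_2,\qquad DIf\to Rf\ \text{ in }L^2\text{ as }\varepsilon\to0. \tag{2.2}$$
The operator $(1-J_s)J_t=(s/t)^2J_s(1-J_t)$ has norm at most $2\min(1,s^2/t^2)$ on $L^\infty$. Therefore
$$\|(1-J_s)If\|_\infty\le3s\|f\|_\infty. \tag{2.3}$$

**Lemma 2.4.** *Let $f\in L^2\cap L^\infty$ and $\delta>0$. Put $f_1=(f-\delta)_+$ and $f_2=(\delta-f)_+$. There is a function $b$ such that*
$$0\le b\le f_2,\qquad\int b\le\int f_1,\qquad w:=I(f_1-b)\ge0,\qquad b=f_2\ \text{ on }\{w>0\}.$$

*Proof.* The operator $I$ is a bounded Stieltjes function of $L$. The reciprocal of a nonzero Stieltjes function is a Bernstein function [17, Theorem 7.3]. By subordination [17, Chapter 13], $I^{-1}$ is the operator of a Dirichlet form $\mathcal E$, and this form is coercive on $L^2$. In particular $\mathcal E(u,u_+)\ge\mathcal E(u_+,u_+)$, and $\mathcal E(u,\phi(u))\ge0$ for nondecreasing Lipschitz $\phi$ with $\phi(0)=0$.

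Note that $f_1\in L^1\cap L^\infty$. Let $\theta_j(r)=\min(jr_+,1)$. Minimizing the corresponding convex functional gives a solution of
$$I^{-1}w_j+b_j=f_1,\qquad b_j=f_2\,\theta_j(w_j).$$
Testing with the negative part of $w_j$ shows that $w_j\ge0$. Testing with $\theta_i(w_j)$ and letting $i\to\infty$ gives $\int b_j\le\int f_1$. Subtracting two consecutive equations and testing with $(w_{j+1}-w_j)_+$ gives $w_{j+1}\le w_j$.

Thus $w_j$ decreases to some $w\ge0$, and a subsequence of $b_j$ converges weakly in $L^2$ to some $b$. On $\{w>0\}$ we have $b_j\to f_2$ pointwise. All assertions follow. ∎

Call $\|f_+\|_\infty+\|f_-\|_\infty$ the *width* of $f$.

**Lemma 2.5.** *Let $f\in L^2$ have width at most $1$, and put $m=\|f\|_2^2$. After replacing $f$ by $-f$ if necessary, we can write $f=\mu+g$ so that, with $v=I\mu$ and $w=Ig$:*

*(a) $\mu$ has width at most $3/4$, and $g$ has width at most $1$;*

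*(b) $\|\mu\|_2^2+\|g\|_2^2\le m$ and $\|\mu\|_2^2\ge m/16$;*

*(c) $w\ge0$ and $|\{w>0\}|\le16m$;*

*(d) $Lv\ge0$ on $\{w>0\}$, and $\int w\,Lv\le m$.*

*Proof.* We may assume $-\alpha\le f\le\beta$, with $0\le\alpha\le\beta$ and $\alpha+\beta=1$. Apply Lemma 2.4 with $\delta=\beta/2\ge1/4$. Put $g=f_1-b$ and $\mu=\min(f,\delta)+b$. Then $-\alpha\le\mu\le\delta$ and $-\alpha-\delta\le g\le\delta$, which is (a).

Since $\int g\ge0$ and $(\delta-\mu)g=-(f_2-b)b\le0$, we have $\langle\mu,g\rangle\ge0$. This gives the first part of (b). Since $\mu=\delta$ on $\{f>\delta\}$,
$$\|g\|_2^2\le\|g\|_1\le2\|f_1\|_1\le2\delta|\{f>\delta\}|\le8\|\mu\|_2^2.$$
Hence $\|f\|_2\le4\|\mu\|_2$.

On $\{w>0\}$ we have $\mu=\delta$, which gives (c). On the same set $\mu\ge J_t\mu$, so $Lv=\mathcal B\mu\ge0$ there. Finally, $\int w\,Lv=\langle Dw,Dv\rangle\le m$ by (2.2). ∎

The next notion replaces small density in a ball. We call a set $S$ *$(\eta,s)$-thin* if
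$$\int_S\psi^2\le\eta\big(\|\psi\|_2^2+s^2\|D\psi\|_2^2\big)\qquad\text{for all }\psi\in\mathcal V.$$

**Lemma 2.6.** *Let $w=Ig$ with $g\in L^2$ and $|g|\le1$, and let $s,\lambda>0$. The set $\{|D(1-J_s)w|>\lambda\}$ is $(C\lambda^{-2},s)$-thin. If $w\ge0$, so is the set $\{w\le s,\ |DJ_sw|>\lambda\}$.*

*Proof.* Let $\xi\in\mathcal V$ vanish outside a set $O$ of finite measure. If $\xi\ge0$, then $\mathcal B\xi\le0$ off $O$ and $\int\mathcal B\xi\ge0$. So $\|\mathcal B\xi\|_1\le2\int_O|\mathcal B\xi|$. Applying this to $\xi_\pm$ and using (2.2), we get for general $\xi$
$$\|\mathcal B\xi\|_1\le4|O|^{1/2}\|D\xi\|_2 .$$

Put $z=(1-J_s)w=I(g-J_sg)$. Then $|z|\le3s$ and
$$|\langle Dz,D\xi\rangle|=|\langle g-J_sg,\mathcal B\xi\rangle|\le8|O|^{1/2}\|D\xi\|_2.$$
Take $\xi=\chi^2z$, where $\chi\in\mathcal V$ satisfies $0\le\chi\le1$ and vanishes off $O$. With $Y=\|\chi Dz\|_2$ we obtain
$$Y^2\le8|O|^{1/2}\big(Y+6s\|D\chi\|_2\big)+6sY\|D\chi\|_2 .$$
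Hence $Y^2\le C(|O|+s^2\|D\chi\|_2^2)$.

We now use Maz'ya's truncations [14]. Given $\psi\in\mathcal V$, take $\chi_j=\min\{1,(2^{-j}|\psi|-1)_+\}$, $j\in\mathbb Z$. Then
$$\psi^2\le16\sum4^j\chi_j^2,\qquad\sum4^j|\{|\psi|>2^j\}|\le2\|\psi\|_2^2,\qquad\sum4^j\|D\chi_j\|_2^2=\|D\psi\|_2^2 .$$
Summing gives $\int\psi^2|Dz|^2\le C(\|\psi\|_2^2+s^2\|D\psi\|_2^2)$, and the first assertion follows.

If $w\ge0$, then $y=J_sw\ge0$ and $|Ly|=s^{-2}|z|\le3/s$. For bounded $\psi$, test with $\psi^2/(y+s)$ to get
$$\int\frac{\psi^2|Dy|^2}{(y+s)^2}\le6s^{-2}\|\psi\|_2^2+4\|D\psi\|_2^2 .$$
Truncation extends this to all $\psi\in\mathcal V$. On $\{w\le s\}$ we have $y\le4s$, which proves the second assertion. ∎

For $V\in\mathcal V$ put $[V]=\big(\int|DV|^2+|DV|^q\big)^{1/q}$. Let $\omega(r)=r^{1-2/q}$ for $r\le1$, and $\omega(r)=1+\log r$ for $r\ge1$.

**Lemma 2.7.** *There is $\gamma=\gamma(p,q)>0$ with the following property. If $S$ is $(\eta,s)$-thin, $V\in\mathcal V$ and $|V|\le h$, then*
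$$\|DJ_sV\|_{L^q(S)}\le C\eta^\gamma\,\omega(h/s)\,[V].$$

*Proof.* We begin with a computation in the style of [6, 20]. Let $1<r\le2$, $0\le g\in L^r\cap L^2$ and $y=J_tg$. Test the equation $y+t^2Ly=g$ with $(y+\kappa)^{r-1}-\kappa^{r-1}$ and let $\kappa\to0$. This gives
$$(r-1)t^2\int_{y>0}y^{r-2}|Dy|^2\le\|g\|_r^r.$$
By Hölder's inequality, for any set $E$,
$$\|tDy\|_{L^r(E)}\le C_r\|g\|_r^{r/2}\|y\|_{L^r(E)}^{1-r/2}. \tag{2.8}$$

Taking $E=X$ shows that $tDJ_t$ is uniformly bounded on $L^r$. Since $\langle(1-J_t)V,g\rangle=t^2\langle DV,DJ_tg\rangle$, duality gives $\|(1-J_t)V\|_{r'}\le Ct\|DV\|_{r'}$. We use this with $r'=q$, and also with $r'=2$ together with $|V|\le h$:
$$\|(1-J_t)V\|_q\le C\min\{t,\ h^{1-2/q}t^{2/q}\}\,[V]. \tag{2.9}$$

Now let $t\ge s$. Since $\|y\|_2^2+t^2\|Dy\|_2^2\le\|g\|_2^2$, thinness gives $\|1_SJ_t\|_{2\to2}\le\eta^{1/2}$. Interpolation with $L^1$ gives $\|1_SJ_t\|_{3/2\to3/2}\le C\eta^{1/3}$. By (2.8), the norm of $1_S\,tDJ_t$ on $L^{3/2}$ is at most $C\eta^{1/12}$. Interpolating with (2.1), we find
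$$\|1_S\,tDJ_t\|_{q\to q}\le C\eta^\gamma\qquad(t\ge s). \tag{2.10}$$

Finally, $-\partial_tJ_t=2t^{-1}J_t(1-J_t)$, so in $L^2$
$$DJ_sV=2\int_s^\infty tDJ_t\big[(1-J_t)V\big]\frac{dt}{t^2}.$$
Insert (2.9) and (2.10), and split the integral at $t=\max(s,h)$. ∎

## 3. Proof of Theorem A

**Proposition 3.1.** *Let $v,w,m$ be as in Lemma 2.5, and put $\mathcal M=m+\|Dv\|_q^q+\|Dw\|_q^q$. There is $\sigma=\sigma(p,q)>0$ such that, for all $\lambda\ge2$,*
$$|\{|Dv|>\lambda,\ |Dw|>3\lambda\}|\le C\lambda^{-q-\sigma}\mathcal M. \tag{3.2}$$

*Proof.* Fix $0<\sigma<\min\{2\gamma q,\ p-q,\ q-2,\ 2\}$. Let $N$ be the least integer with $2^N\ge\lambda^q$, so that $3\le N\le C\log\lambda$. For $k\in\mathbb Z$ put
$$X_k=\{2^{k-1}<w\le2^k\},\qquad s_k=2^{k-3N}.$$
We have $Dw=0$ a.e. outside $\bigcup X_k$. On $X_k$ we write
$$Dw=DJ_{2^k}w+D(J_{s_k}-J_{2^k})w+D(1-J_{s_k})w.$$
Let $S_k,S_k',S_k''$ be the subsets of $X_k$ on which the first, second and third term, respectively, exceeds $\lambda$ in norm. It suffices to bound
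$$\sum|S_k|,\qquad\sum|S_k'|,\qquad\sum|S_k''\cap\{|Dv|>\lambda\}|$$
by the right side of (3.2).

*Step 1: the sets $S_k$.* Put $w_j=\min\{(w-2^{j-1})_+,2^{j-1}\}$. Then $Dw_j=1_{X_j}Dw$ and $w=\sum w_j$ in $\mathcal V$. Moreover $\sum[w_j]^q\le\mathcal M$. Write $DJ_{2^k}w=F_k+G_k$, where
$$F_k=\sum_{j\le k+N}DJ_{2^k}w_j,\qquad G_k=\sum_{j>k+N}DJ_{2^k}w_j.$$
By Lemma 2.6, $S_k$ is $(C\lambda^{-2},2^k)$-thin. Lemma 2.7 and Young's inequality for sequences give
$$\sum_k\|F_k\|_{L^q(S_k)}^q\le C\lambda^{-2\gamma q}\sum_k\Big(\sum_{j\le k+N}\omega(2^{j-k})[w_j]\Big)^q\le C\lambda^{-2\gamma q}N^{2q}\mathcal M. \tag{3.3}$$

To estimate $G_k$, let $j>k+N$, $s=2^k$ and $y=J_sw_j$. Put $\chi=1-2^{2-j}w_{j-1}$. Then $0\le\chi\le1$, $\chi w_j=0$, and $\chi=1$ on $X_k$. Testing $y+s^2Ly=w_j$ with $\chi\min(y,5s)$ gives
$$\int_{y<5s}\chi|Dy|^2\le5s\|Dy\|_2\|D\chi\|_2\le20\cdot2^{k-j}\|Dw_j\|_2\|Dw_{j-1}\|_2 .$$
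On $X_k$ we have $0\le y\le J_sw\le4s$, by (2.3). Hence
$$\|DJ_{2^k}w_j\|_{L^2(X_k)}\le C2^{(k-j)/2}\big(\|Dw_j\|_2+\|Dw_{j-1}\|_2\big).$$
Young's inequality now yields $\sum_k\|G_k\|^2_{L^2(X_k)}\le C2^{-N}m$. Combining this with (3.3) and Chebyshev's inequality,
$$\sum|S_k|\le C\big(\lambda^{-q-2\gamma q}N^{2q}+\lambda^{-q-2}\big)\mathcal M .$$

*Step 2: the sets $S_k'$.* We have $J_{s/2}-J_s=\frac34J_{s/2}(1-J_s)$. By (2.1) and (2.3),
$$\|D(J_{s/2}-J_s)w\|_p^p\le Cs^{-p}\|(1-J_s)w\|_p^p\le Cs^{-2}\|(1-J_s)w\|_2^2 .$$
By the spectral theorem, the sum of the right side over $s\in2^{\mathbb Z}$ is at most $C\|Dw\|_2^2\le Cm$. Each $J_{s_k}-J_{2^k}$ is a sum of $3N$ such differences. Therefore
$$\sum|S_k'|\le CN^p\lambda^{-p}m .$$

*Step 3: the sets $S_k''$.* These sets are thin at the scale $s_k$. We replace $v$ near them by small functions that are nearly smooth at this scale. Put
$$\rho=|Dv|+|Dw|,\qquad Y_k=X_{k-1}\cup X_k\cup X_{k+1},\qquad e_k=\int_{Y_k}\rho^2 .$$
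Fix $k$, and write $s=s_k$ and $h=2^{k-N}$. Let $\chi$ be the piecewise linear function of $w$ that equals $1$ for $2^{k-1}\le w\le2^k$ and vanishes for $w\le2^{k-2}$ and for $w\ge2^{k+1}$. Then $|D\chi|\le2^{2-k}|Dw|1_{Y_k}$. For $\alpha\in\{0,\pi/2\}$ define
$$\vartheta=v/h+\alpha,\qquad V=V_{k,\alpha}=h\chi\sin\vartheta .$$
Then
$$DV=\chi\cos\vartheta\,Dv+h\sin\vartheta\,D\chi,\qquad|DV|\le\rho1_{Y_k}.$$
On $X_k$ we have $|DV_{k,0}|^2+|DV_{k,\pi/2}|^2=|Dv|^2$. Put $Z=Z_{k,\alpha}=V-J_sV$. At almost every point of $X_k$ where $|Dv|>\lambda$, there is thus an $\alpha$ for which
$$|DJ_sV|>\lambda/4\qquad\text{or}\qquad|DZ|>\lambda/4 . \tag{3.4}$$

By Lemma 2.6, $S_k''$ is $(C\lambda^{-2},s)$-thin. Since $h/s=2^{2N}$, Lemma 2.7 gives
$$\sum_{k,\alpha}\|DJ_{s_k}V_{k,\alpha}\|^q_{L^q(S_k'')}\le C\lambda^{-2\gamma q}N^q\mathcal M. \tag{3.5}$$

It remains to estimate $Z$. We have $|Z|\le2h$ and
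$$s^{-2}\|Z\|_2^2+\|DZ\|_2^2=\langle DV,DZ\rangle .$$
In particular $\|DZ\|_2\le e_k^{1/2}$ and $\|Z\|_2\le se_k^{1/2}$. By the product rule,
$$\langle DV,DZ\rangle=\langle Lv,\chi Z\cos\vartheta\rangle+\int\big(h\sin\vartheta\,DZ-Z\cos\vartheta\,Dv\big)\cdot D\chi+\frac1h\int\chi Z\sin\vartheta\,|Dv|^2 .$$
We bound the three terms in turn.

- Since $Lv\ge0$ and $w>2^{k-2}$ on $Y_k$, the first is at most $2^{3-N}\int_{Y_k}w\,Lv$.
- The second is at most $C2^{-N}e_k$.
- In the third we separate $\{\rho>\lambda^2\}$ from its complement, and obtain the bound $2\lambda^{4-2q}\int_{Y_k}\rho^q+\lambda^2(s/h)e_k$.

The sets $Y_k$ overlap at most three times, and $s/h\le\lambda^{-2q}$. Using Lemma 2.5(d), we conclude that
$$\sum_{k,\alpha}\|DZ_{k,\alpha}\|_2^2\le C\big(\lambda^{-q}+\lambda^{4-2q}\big)\mathcal M. \tag{3.6}$$
Now (3.4)–(3.6) and Chebyshev's inequality give
$$\sum|S_k''\cap\{|Dv|>\lambda\}|\le C\big(\lambda^{-q-2\gamma q}N^q+\lambda^{-q-2}+\lambda^{2-2q}\big)\mathcal M .$$
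Since $N\le C\log\lambda$, the three steps prove (3.2). ∎

**Proof of Theorem A.** Condition (ii) implies (i) by analyticity, because $De^{-tL}=RL^{1/2}e^{-tL}$.

For the converse, let $\mathcal N$ be the least constant such that
$$\|DIf\|_q^q\le\mathcal N\|f\|_2^2\quad\text{for all }f\in L^2\text{ of width at most }1. \tag{3.7}$$
It is finite because $DI$ is bounded on $L^q$. Decompose such an $f$ as in Lemma 2.5. Parts (a) and (b) give
$$\|Dv\|_q^q+\|Dw\|_q^q\le\mathcal N\Big(\big(\tfrac34\big)^{q-2}\|\mu\|_2^2+\|g\|_2^2\Big)\le(1-c)\mathcal Nm,$$
where $c=\frac1{16}\big(1-(3/4)^{q-2}\big)>0$.

Let $\beta=\min(|Dv|,|Dw|)$. We have $\|\beta\|_2^2\le m$ and $\mathcal M\le(1+\mathcal N)m$. Integrating (3.2) gives, for any $\lambda_0\ge6$,
$$\int\beta^q\le\lambda_0^{q-2}m+C\lambda_0^{-\sigma}(1+\mathcal N)m .$$
Pointwise,
$$|Dv+Dw|^q\le(1+c)\big(|Dv|^q+|Dw|^q\big)+C\beta^q.$$
Integrating and taking the supremum over $f$, we obtain
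$$\mathcal N\le\big(1-c^2+C\lambda_0^{-\sigma}\big)\mathcal N+C\lambda_0^{q-2}.$$
Choosing $\lambda_0$ large gives $\mathcal N\le C$, uniformly in $\varepsilon$.

By (2.2) and Fatou's lemma, $\|R1_E\|_q\le C|E|^{1/q}$ for all sets $E$ of finite measure. This holds for every $q\in(2,p)$. The Marcinkiewicz theorem, in its restricted form, gives boundedness on $L^q$ for $2<q<p$.

For $1<q<2$ we recall the argument of [16, 5]. Let $0\le f\in L^1\cap L^\infty$ and $\delta>0$, and apply Lemma 2.4. The function $\mu=\min(f,\delta)+b$ satisfies $0\le\mu\le\delta$ and $\|\mu\|_1\le\|f\|_1$. It equals $\delta$ on $\{w>0\}$, and $DIf=DI\mu$ outside that set. Hence
$$|\{|DIf|>\delta\}|\le|\{w>0\}|+\delta^{-2}\|\mu\|_2^2\le2\|f\|_1/\delta.$$
So $R$ is of weak type $(1,1)$, and interpolation completes the proof. ∎

## 4. The Dirichlet Problem on an Arbitrary Open Set

In this section we prove Theorem B. Here $D=A^{1/2}\nabla$ and $\mathcal V=W^{1,2}_0(\Omega)$. Constants may depend on $n$, $p$, the ellipticity, and the constant in the hypothesis.

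We use two standard facts, valid for every open $\Omega$. First, the kernels of $e^{-t\mathcal L}$ and $t\mathcal Le^{-t\mathcal L}$ are bounded by $C\Gamma_t(x-y)$, where $\Gamma_t(x)=t^{-n/2}e^{-c|x|^2/t}$ [15, Chapter 6]. Consequently the kernel of $I$ is at most $C|x-y|^{1-n}$, and
$$J_t1_E(x)\le Ce^{-c\operatorname{dist}(x,E)/t},\qquad\|J_t^n\|_{2\to\infty}\le Ct^{-n/2}.$$
Second, $\cos(\tau\sqrt{\mathcal L})$ enlarges supports by a distance at most $C|\tau|$ [19].

The next two lemmas adapt arguments of [18, Lemma 2.14] and [7].

**Lemma 4.1.** *Assume (i). If $u\in\mathcal V$ and $\mathcal Lu=g$ in $\Omega\cap2Q$, where $Q$ has side $\ell$, then*
$$\|\nabla u\|_{p,Q}\le C\big(\ell^{-1}\|u\|_{2,2Q}+\ell\|g\|_{L^\infty(2Q)}\big).$$

*Proof.* Normalize $\|g\|_{L^\infty(2Q)}=1$. For each dyadic subcube $P$ of $Q$, let $u_P\in W^{1,2}_0(\Omega\cap2P)$ solve $\mathcal Lu_P=g$ in $\Omega\cap2P$. The energy estimate gives $\|\nabla u_P\|_{2,2P}\le C\ell(P)$ and $\|u_P\|_{2,2P}\le C\ell(P)^2$.

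If $P'$ is a child of $P$, then (1.4) applies to $u_P-u_{P'}$ on $P'$. It gives $\|\nabla(u_P-u_{P'})\|_{p,P'}\le C\ell(P)$. Let $F_j=\sum1_P\nabla u_P$, summed over the cubes of generation $j$. Then $\|F_j-F_{j+1}\|_{p,Q}\le C2^{-j}\ell$, and $F_j\to0$ in $L^2$. Hence $\|\nabla u_Q\|_{p,Q}\le C\ell$. Finally, apply (1.4) to $u-u_Q$. ∎

**Lemma 4.2.** *In Theorem B, (i) implies (ii), and each of (ii) and (iii) implies (i).*

*Proof.* Assume (i), and let $u=e^{-t\mathcal L}f$. On a cube of side $\sqrt t$, Lemma 4.1 gives
$$\|\nabla u\|_{p,Q}\le Ct^{-1/2}\inf_Q\,\Gamma_{2t}*|f|.$$
Summing $p$-th powers over a grid proves (ii).

Conversely, let $u$ and $Q$ be as in (i). Put $\tilde u=\chi u$, where $\chi\in C_c^\infty(2Q)$, $0\le\chi\le1$ and $\chi=1$ on $\frac32Q$. If $\xi\in L^2(\Omega)$ is supported in $Q$ and $|\tau|\le c\ell$, then
$$\zeta=\int_0^\tau(\tau-r)\cos(r\sqrt{\mathcal L})\xi\,dr$$
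belongs to $\mathcal V$ and vanishes outside $\frac54Q$. Therefore
$$\langle(1-\cos\tau\sqrt{\mathcal L})\tilde u,\xi\rangle=\langle D\tilde u,D\zeta\rangle=0.$$

Choose an even Schwartz function $\phi$ with $\phi(0)=1$ and $\operatorname{supp}\hat\phi\subset[-c,c]$. It follows that $U=\phi(\ell\sqrt{\mathcal L})\tilde u$ equals $u$ on $Q$. By the spectral theorem and the bound on $J_\ell^n$,
$$\|(\ell\sqrt{\mathcal L})^jU\|_r\le C\ell^{n/r-n/2}\|\tilde u\|_2\qquad(j=0,1,2;\ 2\le r\le\infty).$$
Under (ii), (2.1) gives $\|\nabla U\|_p\le C\ell^{-1}\|(1+\ell^2\mathcal L)U\|_p$. Under (iii), we have $\|\nabla U\|_p\le C\|\sqrt{\mathcal L}U\|_{p,1}$, and we use
$$\|h\|_{p,1}\le C\|h\|_2^{2/p}\|h\|_\infty^{1-2/p}. \tag{4.3}$$
In both cases (1.4) follows. ∎

**Proof of Theorem B.** It remains to derive (iii) from (i) and (ii). Define $\mathcal N$ by (3.7) with $q=p$. It is finite by (ii). Decompose $f$ as in Lemma 2.5. We claim that, for every $\lambda\ge1$,
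$$\|Dw\|_p^p\le\big(C_\lambda+C\lambda^{-2}\mathcal N\big)m. \tag{4.4}$$

Grant this for the moment. Since $\|Dv\|_p^p\le(3/4)^{p-2}\mathcal Nm$, we get
$$\mathcal N^{1/p}\le\big(\tfrac34\big)^{1-2/p}\mathcal N^{1/p}+\big(C_\lambda+C\lambda^{-2}\mathcal N\big)^{1/p}.$$
Taking $\lambda$ large gives $\mathcal N\le C$. Thus $\|R1_E\|_p\le C|E|^{1/p}$, which is (iii).

The proof of (4.4) is a stopping argument in the spirit of [3, 18]. Since we cannot subtract constants from solutions, we first construct substitutes for them. Let $\theta=c_0/\lambda$, with $c_0$ small, and put
$$E_k=\{2^{k-1}<w<2^{k+2}\},\qquad e_k=2^kJ_{\theta2^k}1_{E_k},\qquad H=|\nabla w|^2+\sum_k|\theta\nabla e_k|^p .$$
By (2.1) and Lemma 2.5(c), $\int H\le Cm$.

Let $\mathcal O$ be the set where the uncentered maximal function of $H$ exceeds $\lambda^2$. Then $|\mathcal O|\le C\lambda^{-2}m$, and $\int_{\mathcal O^c}|\nabla w|^p\le C\lambda^{p-2}m$. Let $Q$ be a Whitney cube of $\mathcal O$, of side $\ell$. The mean of $H$ over any cube containing $Q$ is at most $C\lambda^2$. Write
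$$w=I(g1_{3Q})+y .$$
By the definition of $\mathcal N$, $\|\nabla I(g1_{3Q})\|_p^p\le C\mathcal N|Q|$. So (4.4) will follow by summation over $Q$, once we show that
$$\|\nabla y\|_{p,Q}\le C_\lambda. \tag{4.5}$$

The kernel bounds give $|I(g1_{3Q})|\le C\ell$. They also give, on $\Omega\cap2Q$,
$$|\mathcal Ly|=|\mathcal B(g1_{(3Q)^c})|\le C/\ell .$$
Let $a$ be the mean of $w$ over $2Q$. By the Poincaré inequality in $\mathbb R^n$, $\|y-a\|_{2,2Q}\le C\lambda\ell$. If $a<2\ell/\theta$, then (4.5) follows from Lemma 4.1.

Otherwise choose $k$ with $2^k\le a<2^{k+1}$, and put $s=\theta2^k\ge\ell$. Let $b$ be the mean of $e_k$ over $2Q$. We claim that $b\ge a/8$.

The Poincaré inequality gives $\|w-a\|_{1,\kappa Q}\le C\lambda\kappa\ell$ for all $\kappa\ge2$. Hence the average of $|w-a|$ over $B(x,r)$, averaged again over $x\in2Q$, is at most $C\lambda(\ell+r)$. By the Gaussian bound, $J_s$ is dominated by a superposition of such ball averages against a measure $d\nu(r)$ with $\int(1+r/s)\,d\nu\le C$. So the mean of $J_s|w-a|$ over $2Q$ is at most $C\lambda s$.

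Now $w\le2^{k+2}1_{E_k}+2|w-a|$, and $J_sw\ge w-3s$ by (2.3). Applying $J_s$ and taking means over $2Q$, we find
$$a-3s\le4b+C\lambda s .$$
Since $s\le c_0a/\lambda$, the claim holds if $c_0$ is small.

We have $|\mathcal Le_k|\le2^ks^{-2}\le(\theta\ell)^{-1}$, and $\|\nabla e_k\|_{p,2Q}\le C_\lambda$ by the bound on $H$. Consider
$$\tilde y=y-\frac ab\,e_k=(y-a)-\frac ab(e_k-b).$$
It belongs to $\mathcal V$, and satisfies $\|\tilde y\|_{2,2Q}\le C_\lambda\ell$ and $|\mathcal L\tilde y|\le C_\lambda/\ell$ on $\Omega\cap2Q$. Lemma 4.1 gives $\|\nabla\tilde y\|_{p,Q}\le C_\lambda$, and (4.5) follows.

The last sentence of the theorem follows from the inclusion $L^{p,1}\subset L^p$ and from Theorem A. ∎

## 5. Proof of Theorem C

For every large integer $\nu$ we construct a weighted metric graph on which $(G_p)$ holds uniformly in $\nu$, while the norm of $R$ from $L^{p,1}$ to $L^{p,\infty}$ is at least $c\nu^{1/p}$. The disjoint union of these graphs proves the theorem. Constants depend only on $p$.

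*The graph.* Put $t_k=2^{\nu+k}$ for $1\le k\le\nu$. Choose an integer $N$ with $N^{p-2}\ge t_\nu$. Let $M=N\nu$ and $s_i=2^{-i}s_0$, and put $a=s_{M+1}$. Divide $\{1,\dots,M\}$ into consecutive blocks $\mathcal I_\nu,\dots,\mathcal I_1$ of size $N$, in this order. The graph has three kinds of edges.

- The *stem* $(a,s_0)$ has density $x^{p-1}$. It is divided into edges by the points $s_i$.
- The edge $T_k$ has length $t_k$ and density $1/t_k$. It joins a vertex $o_k$ to a free end.
- For $i\in\mathcal I_k$, the edge $C_i$ has length $l_i=Nt_ks_i$ and density $s_i^{p-1}$. It joins $s_i$ to $o_k$.

Let $\mathcal V$ consist of the continuous $W^{1,2}$ functions vanishing at $a$, at $s_0$ and at the free ends. Let $Du=u'$. Write $|e|$ for the measure of an edge $e$, and put
$$c_i=s_i^{p-1}/l_i,\qquad\kappa=\sum_i\big(c_i+|C_i|^{1/p'}\big).$$
Note that $l_{i+1}\le l_i/2$. We take $s_0$ so small that $l_1\le1$ and $\kappa t_\nu^3\le1$.

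*Verification of $(G_p)$.* By analyticity, it suffices to show that $\|u'\|_p\le C$ whenever $\|u\|_p\le t$ and $F=Lu$ satisfies $\|F\|_p\le1/t$.

Call an edge *long* if its length is at least $t$, and *short* otherwise. On any interval $\Delta$ of length $t$ inside an edge,
$$\sup_\Delta\big(|u|/t+|u'|\big)\le C|\Delta|^{-1/p}\big(t^{-1}\|u\|_{L^p(\Delta)}+t\|F\|_{L^p(\Delta)}\big). \tag{5.1}$$
So the long edges contribute at most $C$ to $\|u'\|_p$. On an edge $e$ of constant density and length $l$, with end values $u_\pm$,
$$|u'|\le|u_+-u_-|/l+l\,|e|^{-1/p}\|F\|_{L^p(e)}. \tag{5.2}$$

If $t<a$, every edge is long. Otherwise let $j$ be least with $s_j\le2t$. The stem edges above $s_j$ are long. Also $|u(s_j)|\le C$, either by (5.1) or because $j=0$.

Let $\phi_i$ be $s_i^{p-1}$ times the derivative of $u$ at $s_i$ in the direction of $C_i$. By the Kirchhoff conditions, on the stem
$$x^{p-1}u'(x)=\phi_0-\int_a^xy^{p-1}F\,dy-\sum_{s_i<x}\phi_i \tag{5.3}$$
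for some constant $\phi_0$. The integral is at most $x^{p-1}/t$ in absolute value. The function $x^{1-p}1_{x>s}$ has norm comparable to $s^{2-p}$ both in $L^1(dx)$ and in $L^p(x^{p-1}dx)$. Put
$$P=1+\sum_{i>j}s_i^{2-p}|\phi_i|.$$
Dividing (5.3) by $x^{p-1}$ and integrating over $(a,s_j)$ gives $a^{2-p}|\phi_0|\le CP$. Hence
$$\sup_{(a,s_j)}|u|+\|u'\|_{L^p(a,s_j)}\le CP. \tag{5.4}$$

We now bound $P$ and $U_k=|u(o_k)|$. Let $i>j$ and $i\in\mathcal I_k$. By (5.1), (5.2) and (5.4),
$$s_i^{2-p}|\phi_i|\le\begin{cases}C(s_i/t)^{1/p}&\text{if }C_i\text{ is long},\\ (U_k+CP)/(Nt_k)+l_i/t&\text{if }C_i\text{ is short}.\end{cases}$$
Summing gives
$$P\le C+\sum U_k/t_k+C2^{-\nu}P.$$

If $T_k$ is long, (5.1) gives $U_k/t_k\le C(t/t_k)^{1/p'}$. If $T_k$ is short, then every $C_i$ is short, and by (5.2) the flux at $o_k$ is at most $\kappa(U_k+CP)$. Integrating along $T_k$ gives
$$U_k\le\kappa t_k^2(U_k+CP)+t_k^2/t.$$
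In total, $\sum U_k/t_k\le C+C2^{-\nu}P$. For large $\nu$ we conclude that
$$P+\sum U_k/t_k\le C .$$

By (5.4), this controls $u'$ on $(a,s_j)$. The short edges $T_k$ and $C_i$ are controlled by (5.2), because $|T_k|=1$ and
$$\sum_{i\in\mathcal I_k}|C_i|\,l_i^{-p}=N(Nt_k)^{1-p}\le t_k^{-p}.$$
This proves $(G_p)$.

*The lower bound.* Let $u_k=L^{-1}(t_k^{-1}1_{T_k})$ and $u=\sum u_k$. The maximum principle gives $0\le u_k\le t_k/2$, so $0\le u\le t_\nu$. The flux at $o_k$ is therefore at most $\kappa t_\nu$. Hence $|u(o_k)-t_k/2|\le1$, and $u\le t_k$ on $T_k$. It follows that
$$\|L^{1/2}u\|_2^2=\langle Lu,u\rangle\le\nu.$$
The formula $L^{1/2}=\frac2\pi\int_0^\infty LJ_t\,dt$ gives
$$\|L^{1/2}u_k\|_\infty\le C\|u_k\|_\infty^{1/2}\|Lu_k\|_\infty^{1/2}\le C.$$
So $\|L^{1/2}u\|_\infty\le C\nu$, and (4.3) yields
$$\|L^{1/2}u\|_{p,1}\le C\nu^{1-1/p}. \tag{5.5}$$

On the stem and on the edges $C_i$ we have $Lu=0$. Hence (5.4) holds with $j=0$, and
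$$s_i^{2-p}\phi_i=\frac{u(o_k)-u(s_i)}{Nt_k}\qquad(i\in\mathcal I_k).$$
These two facts give $P\le C\nu$, and then $u(s_i)\le C\nu$. Since $t_k\ge2^\nu$, we get $s_i^{2-p}\phi_i\ge1/(4N)$ for large $\nu$.

Dividing (5.3) by $x^{p-1}$ and integrating over the whole stem now gives $a^{2-p}\phi_0\ge c\nu$. Thus $u'\ge c\nu/a$ on $(a,2a)$, a set of measure comparable to $a^p$. So
$$\|RL^{1/2}u\|_{p,\infty}=\|u'\|_{p,\infty}\ge c\nu.$$
Comparing with (5.5) completes the proof. ∎

## References

1. P. Auscher, T. Coulhon, X. T. Duong and S. Hofmann, *Riesz transform on manifolds and heat kernel regularity*, Ann. Sci. École Norm. Sup. 37 (2004), 911–957.
2. F. Bernicot and D. Frey, *Riesz transforms through reverse Hölder and Poincaré inequalities*, Math. Z. 284 (2016), 791–826.
3. L. A. Caffarelli and I. Peral, *On $W^{1,p}$ estimates for elliptic equations in divergence form*, Comm. Pure Appl. Math. 51 (1998), 1–21.
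4. P. Chen, X. T. Duong, J. Li and L. Yan, *Riesz transforms on complete Riemannian manifolds for $p>2$*, arXiv:2611.35488.
5. R. Chen, R. Jiang, B. Li and H.-Q. Li, *The Coulhon–Duong conjecture for the Riesz transform on complete Riemannian manifolds*, arXiv:2609.23503.
6. T. Coulhon and X. T. Duong, *Riesz transform and related inequalities on noncompact Riemannian manifolds*, Comm. Pure Appl. Math. 56 (2003), 1728–1751.
7. T. Coulhon, R. Jiang, P. Koskela and A. Sikora, *Gradient estimates for heat kernels and harmonic functions*, J. Funct. Anal. 278 (2020), 108398.
8. A. Hassell and A. Sikora, *Riesz transforms in one dimension*, Indiana Univ. Math. J. 58 (2009), 823–852.
9. D. He, *Endpoint estimates for Riesz transform on manifolds with ends*, Ann. Mat. Pura Appl.
10. D. He, *Riesz transform on complete Riemannian manifolds via harmonic annihilation*, arXiv:2612.03371.
11. R. Jiang, *Riesz transform via heat kernel and harmonic functions on non-compact manifolds*, Adv. Math. 377 (2021), 107464.
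12. R. Jiang and F. Lin, *Riesz transform on exterior Lipschitz domains and applications*, arXiv:2203.00835.
13. R. Killip, M. Visan and X. Zhang, *Riesz transforms outside a convex obstacle*, Int. Math. Res. Not. (2016), 5875–5921.
14. V. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011.
15. E. M. Ouhabaz, *Analysis of Heat Equations on Domains*, Princeton Univ. Press, 2005.
16. Ouyang, Spector and Stockdale, *A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\mathbb R^n$*, arXiv:2608.18068.
17. R. Schilling, R. Song and Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter, 2012.
18. Z. Shen, *Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators*, Ann. Inst. Fourier 55 (2005), 173–197.
19. A. Sikora, *Riesz transform, Gaussian bounds and the method of wave equation*, Math. Z. 247 (2004), 643–662.
20. E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton Univ. Press, 1970.
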